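\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Uniform asymptotic vanishing of syzygies]{Uniform asymptotic vanishing of syzygies\\ of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Park's asymptotic vanishing theorem controls the syzygies of a projective variety when the embedding line bundle moves along an ample ray. For smooth complex varieties, we prove a vanishing theorem that holds for all sufficiently positive line bundles at once: the $p$-th syzygies of weight $q$ vanish for $p$ up to a fixed multiple of the least degree of a $(q-1)$-dimensional subvariety. In general this range is optimal up to the constant. We deduce it from an effective theorem whose constant depends only on the dimension.
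\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers, and varieties and subvarieties are irreducible. Let $X$ be a smooth projective variety of dimension $n\geq 1$, let $L$ be a very ample line bundle, and let $B$ be a coherent sheaf on $X$. The \emph{Koszul cohomology group} $K_{p,q}(X,B;L)$ is the middle cohomology of
$$
\wedge^{p+1}H^0(L)\otimes H^0(B\otimes L^{q-1})\to\wedge^{p}H^0(L)\otimes H^0(B\otimes L^{q})\to\wedge^{p-1}H^0(L)\otimes H^0(B\otimes L^{q+1}).
$$
It is the space of $p$-th syzygies of weight $q$ of the module $\bigoplus_j H^0(X,B\otimes L^j)$ over the symmetric algebra of $H^0(X,L)$. The line bundle $L$ has the \emph{property $N_k$} when $K_{p,q}(X,\sO_X;L)=0$ for all $p\leq k$ and $q\geq 2$. When comparing line bundles, we use additive notation, and write $L\succeq L'$ if $L-L'$ is nef and $L\succ L'$ if $L-L'$ is ample.

\medskip

Green \cite{Green1} asked how these groups behave when $L$ becomes very positive. The question has mostly been studied for the sequence $L_d=dA+P$, with $A$ a fixed ample divisor and $P$ a fixed divisor. For a line bundle $B$ and $2\leq q\leq n$, Ein--Lazarsfeld \cite{EL2} found nonzero syzygies of weight $q$ at an index $p$ of order $d^{q-1}$, and conjectured that none occur at an index of smaller order. Building on a reduction of Raicu \cite{Raicu}, Park \cite[Theorem 1.1]{Park1} proved the conjecture: there is a constant $C>0$, depending on $X,A,B,P$, such that
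$$
K_{p,q}(X,B;L_d)=0\quad\text{for $0\leq p\leq Cd^{q-1}$ and $d\gg0$.}
$$
The shape of the whole Betti table along such a ray was then described in \cite{Park2}.

\medskip

A line bundle can also become large while staying near the boundary of the nef cone. Bruce \cite{Bruce} began the study of this situation with nonvanishing theorems for products of two projective spaces, and she pointed out the need for vanishing theorems. The bound of \cite[Theorem 1.2]{Park1} for products of projective spaces involves only the smallest of the degrees, so it does not detect such growth. On a general variety there is a further obstacle. A nef divisor need not come from any morphism, and then the reduction to products of projective spaces is unavailable.

\medskip

Our main result places no restriction on the direction in which $L$ grows. For an ample line bundle $L$ and $1\leq s\leq n$, put
$$
\Delta_s(L):=\min\{(L^s\cdot V)\mid V\subseteq X\text{ is a subvariety of dimension }s\}.
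$$

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n$, and let $B$ be a coherent sheaf on $X$. There are an ample line bundle $A_0$ and a constant $C>0$, depending only on $X$ and $B$, such that every line bundle $L\succeq A_0$ is very ample and satisfies
$$
K_{p,q}(X,B;L)=0\quad\text{for $2\leq q\leq n+1$ and $0\leq p\leq C\,\Delta_{q-1}(L)$.}
$$
\end{theorem}

If $A$ is ample, then $\Delta_{q-1}(dA+P)$ has order $d^{q-1}$, and we recover Park's theorem for smooth complex varieties. His theorem also covers singular varieties and positive characteristic, which ours does not. Now let $A$ be merely nef, and let $P\succeq A_0$. If $\nu$ is the least numerical dimension of $A|_V$ over all subvarieties $V$ of dimension $q-1$, then $\Delta_{q-1}(dA+P)\geq d^{\nu}$. Hence
$$
K_{p,q}(X,B;dA+P)=0\quad\text{for $0\leq p\leq Cd^{\nu}$ and all $d\geq 1$.}
$$
In particular, $dA+P$ has the property $N_k$ for $k\leq Cd$ as soon as $A$ has positive degree on every curve. For instance, Mumford's ruled surface \cite[Example 1.5.2]{Laz} carries such a divisor with $A^2=0$. There $h^0(dA+P)$ grows linearly in $d$, so the resolution is linear for a positive proportion of its length, although the Seshadri constants of $dA+P$ are only $O(\sqrt d)$.

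\medskip

The next statement shows that, in a theorem valid for all $B$, the number $\Delta_{q-1}(L)$ cannot be replaced by one of larger order. This is so on every $X$ and in every direction of growth.

\begin{proposition}\label{prop:sharp}
Let $2\leq q\leq n+1$, and let $B$ be a line bundle with $H^{q-1}(V,B|_V)\neq0$ for every subvariety $V$ of dimension $q-1$. One can choose $A_0$ in Theorem \ref{thm:main} so that, for every $L\succeq A_0$,
$$
K_{p,q}(X,B;L)\neq0\quad\text{for some $p<\Delta_{q-1}(L)$.}
$$
The hypothesis holds for $B=A^{-q}$ with $A$ very ample. It also holds for $B=\sO_X$ when $X$ has a finite morphism to an abelian variety.
\end{proposition}

Theorem \ref{thm:main} comes from an effective statement in which the constant does not depend on $X$. Set
$$
t=t(n):=(2n)^{2^{n+1}}\quad\text{and}\quad m=m(n):=3n^2(n+2)^n(nt+1).
$$

\begin{theorem}\label{thm:eff}
Let $X$ be a smooth projective variety of dimension $n$, and let $H$ be a very ample line bundle with $H\succeq K_X$. If $L$ and $B$ are line bundles with $L\succeq mH$ and $L+B\succeq mH$, then
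$$
K_{p,q}(X,B;L)=0\quad\text{for $2\leq q\leq n+1$ and $p+q<\Delta_{q-1}(H)$.}
$$
\end{theorem}

Both theorems rest on the following result about the kernel $M_L$ of the evaluation map $H^0(X,L)\otimes\sO_X\to L$. Recall that a line bundle $G$ is \emph{$k$-very ample} if every finite subscheme of length at most $k+1$ imposes independent conditions on $H^0(X,G)$.

\begin{theorem}\label{thm:kva}
Let $X$ be a smooth projective variety of dimension $n$, and let $G$ be a $k$-very ample line bundle with $k\geq1$. If $L$ and $B$ are line bundles with $L\succ K_X+nG$ and $B\succ K_X+ntG$, then
$$
H^i(X,\wedge^NM_L\otimes B)=0\quad\text{for $i>0$ and $0\leq N\leq k$.}
$$
In particular, $K_X+dG+Q$ has the property $N_{k-1}$ for every $d>nt$ and every nef $Q$.
\end{theorem}

The essential feature is that the multiples of $G$ do not depend on $k$. By comparison, the theorem of Ein--Lazarsfeld \cite{EL1} gives the property $N_{k-1}$ for $d\geq n+k$ when $G$ is very ample. The link between higher order embeddings and syzygies of weight one was developed in \cite{EL3,Rathmann} for curves, where the results are much sharper than ours. In higher dimension, it was studied in \cite{ELY,Agostini} for fixed $p$ and $L$ asymptotically large.

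\medskip

Here is an outline of the proof. Following Green \cite{Green2}, we compute the cohomology of $M_L^{\otimes N}$ on $X\times X^N$ with the ideal $\sI$ of the diagonals $x_0=x_i$. Lazarsfeld--Pareschi--Popa \cite{LPP} realized $\sI$ as a multiplier ideal on abelian varieties and applied Nadel vanishing (see also \cite{KL}). Their construction needs Seshadri constants of size $N$, which we do not have. We use instead that $\wedge^NM_L$ involves only the functions that are alternating in $x_1,\ldots,x_N$, as in Voisin's approach \cite{Voisin}. It therefore suffices to find a multiplier ideal $\sJ\subseteq\sI$ that has the same alternating part as $\sI$.

To construct $\sJ$, we divide $x_1,\ldots,x_N$ into $t$ groups, add $x_0$ to each group, and multiply the $t$ resulting Vandermonde determinants of sections of $G$. These products have bounded degree in each variable, but they have unwanted zeros where the $x_i$ collide with one another. The main new point, Proposition \ref{prop:split}, is that along any valuation some division into groups makes the unwanted vanishing small compared with that of every alternating function. This gives Theorem \ref{thm:kva}. We reach higher weights by cutting with very general hypersurfaces.

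\medskip

Section \ref{sec:prelim} contains the background material and some lemmas on interpolation and linear spans. The results above are proved in Section \ref{sec:van}, and Section \ref{sec:open} records what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Koszul Cohomology}
We compute Koszul cohomology with the following standard fact.

\begin{proposition}[{\cite[Proposition 2.1]{Park1} and its proof}]\label{prop:koszul}
Let $L$ be very ample and $B$ be coherent. If $H^i(X,B\otimes L^j)=0$ for all $i,j>0$, then for $p\geq0$ and $q\geq2$,
$$
K_{p,q}(X,B;L)=H^1(X,\wedge^{p+1}M_L\otimes B\otimes L^{q-1})=H^{q-1}(X,\wedge^{p+q-1}M_L\otimes B\otimes L).
$$
In particular, $K_{p,q}(X,B;L)=0$ for $q\geq n+2$.
\end{proposition}

We will repeatedly use a consequence of Kodaira vanishing and Castelnuovo--Mumford regularity. If $H$ is very ample, then any $L\succ K_X+nH$ is globally generated and has no higher cohomology, and any $L\succeq K_X+(n+2)H$ is very ample.

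\medskip

For $N\geq1$, let $Y:=X\times X^N$, with projections $x_0,x_1,\ldots,x_N$ to $X$. Let $\sI_i$ be the ideal of the diagonal $\{x_0=x_i\}$, and put $\sI:=\sI_1\cap\cdots\cap\sI_N$. The symmetric group $\mf S_N$ permutes the last $N$ factors, and a superscript $\sgn$ denotes the part on which it acts by the sign character.

\begin{lemma}[cf. \cite{Green2,ELY}]\label{lem:diag}
If $L$ is globally generated and has no higher cohomology, then for every line bundle $B$,
$$
H^i(X,\wedge^NM_L\otimes B)=H^i\big(Y,\sI\otimes(B\boxtimes L^{\boxtimes N})\big)^{\sgn}.
$$
\end{lemma}

\begin{proof}
At each point, the nontrivial ideals among the $\sI_i$ are generated by disjoint sets of local coordinates. Thus $\sI=\sI_1\otimes\cdots\otimes\sI_N$. For $N=1$, the sheaf $\sI_1\otimes x_1^*L$ is flat over the first factor, and its derived direct image is $M_L$. The K\"unneth formula over $X$ then gives $Rx_{0*}(\sI\otimes(\sO_X\boxtimes L^{\boxtimes N}))=M_L^{\otimes N}$, with $\mf S_N$ permuting the factors. Now tensor with $B$ and take the sign part of the cohomology.
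\end{proof}

\subsection{Multiplier Ideals}
Let $Y$ be a smooth projective variety, $\mf a\subseteq\sO_Y$ a nonzero ideal, and $c$ a positive integer. For a prime divisor $E$ on a smooth birational model $Y'\to Y$, let $\alpha(E):=1+\ord_EK_{Y'/Y}>0$ be its log discrepancy. We need four facts (see \cite[Chapter 9]{Laz}).
\begin{enumerate}
\item[(M1)] A function $f$ on an open set $\Omega$ lies in the multiplier ideal $\sJ(\mf a^c)$ if and only if $\ord_Ef+\alpha(E)>c\ord_E\mf a$ for every $E$ whose center meets $\Omega$.
\item[(M2)] If $z_1,\ldots,z_l$ belong to a system of local coordinates at a point of the center of $E$, then $\alpha(E)\geq\sum_i\ord_Ez_i$.
\item[(M3)] (Nadel) If $D$ and $F$ are line bundles, $\mf a\otimes D$ is globally generated, and $F\succ K_Y+cD$, then $H^i(Y,F\otimes\sJ(\mf a^c))=0$ for $i>0$.
\item[(M4)] (Skoda) $\sJ(\mf a^{\dim Y})\subseteq\mf a$.
\end{enumerate}

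\begin{lemma}\label{lem:interp}
Let $\xi\subseteq X$ be a finite subscheme and $D$ a line bundle. Suppose that every point of $\xi$ is isolated in the common zero locus of $H^0(X,\sI_\xi\otimes D)$. Then $\xi$ imposes independent conditions on every line bundle $G\succ K_X+nD$.
\end{lemma}

\begin{proof}
Let $\mf b\subseteq\sI_\xi$ be the ideal generated by these sections, and let $Z$ be the subscheme defined by $\sJ(\mf b^n)$. By (M4), $Z$ contains $\xi$. As $Z$ is supported in the zero locus of $\mf b$, the points of $\xi$ are isolated in $Z$. Hence $H^0(Z,G)\to H^0(\xi,G)$ is surjective. By (M3), so is $H^0(X,G)\to H^0(Z,G)$.
\end{proof}

\subsection{Linear Spans of Subvarieties}
For a subvariety $V\subseteq X$ and a line bundle $D$, let $h_V(D)$ be the rank of $H^0(X,D)\to H^0(V,D|_V)$. This number does not decrease when a globally generated line bundle is added to $D$. The next lemma is in the spirit of the lower bounds for Hilbert functions in \cite{CP,Sombra}.

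\begin{lemma}\label{lem:span}
Let $H\succeq K_X$ be very ample. Then $h_V\big((n+2)^nH\big)\geq\Delta_s(H)$ for every subvariety $V$ of dimension $s\geq1$.
\end{lemma}

\begin{proof}
Put $H_j:=(n+2)^jH$, and let $Z_j$ be the common zero locus of $H^0(X,\sI_V\otimes H_j)$. Then $Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_n\supseteq V$. Choose irreducible components $V_j$ of $Z_j$ with $V\subseteq V_n\subseteq\cdots\subseteq V_0$. These $n+1$ varieties have dimensions between $1$ and $n$, so $V_j=V_{j+1}=:V'$ for some $j<n$. Since $V\subseteq V'\subseteq Z_{j+1}$, we have
$$
h_{V'}(H_{j+1})=h_V(H_{j+1})\leq h_V(H_n).
$$
Let $l:=\dim V'\geq s$. Cutting $V'$ with $l$ general members of $|H|$ gives a set $\xi$ of $(H^l\cdot V')$ distinct points, none of which lies on another component of $Z_j$. The common zero locus of $H^0(X,\sI_\xi\otimes H_j)$ is contained in $Z_j$ and in these $l$ divisors, so the points of $\xi$ are isolated in it. As $H_{j+1}\succ K_X+nH_j$, Lemma \ref{lem:interp} yields $h_{V'}(H_{j+1})\geq(H^l\cdot V')$. Finally, $H^{l-s}\cdot V'$ is represented by a nonzero effective $s$-cycle, so $(H^l\cdot V')\geq\Delta_s(H)$.
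\end{proof}

For a subscheme $V$ of a projective space, we write $\langle V\rangle$ for its linear span.

\begin{lemma}\label{lem:cut}
Let $Z\subseteq\nP^r$ be a variety of dimension at most $n$, let $s\geq2$, and let $\Delta$ be an integer. Suppose that $\dim\langle V\rangle+1\geq\Delta$ for all $s$-dimensional subvarieties $V\subseteq Z$. If $D\subseteq\nP^r$ is a very general hypersurface of degree $2n$, then the same inequality holds for all $(s-1)$-dimensional subvarieties of $Z\cap D$.
\end{lemma}

\begin{proof}
Consider the subvarieties $V\subseteq Z$ of dimension $s-1$ with $h:=\dim\langle V\rangle+1<\Delta$. Note that $h\geq2$. They are parametrized by countably many locally closed subvarieties $\mathcal V$ of the Hilbert scheme, on each of which $h$ is constant and $V\mapsto\langle V\rangle$ is a morphism to a Grassmannian. By hypothesis, $Z\cap\langle V\rangle$ has dimension less than $s$, so $V$ is one of its irreducible components. The morphism therefore has finite fibers. Since $\langle V\rangle$ is spanned by $h$ points of $Z$, we get $\dim\mathcal V\leq nh$.

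For nonzero spaces $W_1,W_2$ of sections of line bundles on a variety, the Hopf lemma gives $\dim W_1W_2\geq\dim W_1+\dim W_2-1$. Thus $V$ imposes at least $2n(h-1)+1>nh$ conditions on forms of degree $2n$. The forms that vanish on some member of $\mathcal V$ therefore lie in a proper closed subset of the space of all forms.
\end{proof}

\section{Uniform Vanishing Theorem}\label{sec:van}

We begin with a local inequality, derive Theorem \ref{thm:kva} from it, and then pass to arbitrary weights.

\subsection{Splitting a Union of Sections}
Let $U$ be a smooth affine variety of dimension $n$. Let $\mf o\supseteq\nC$ be a discrete valuation ring with valuation $v$, uniformizer $\varpi$, and residue field $\kappa$. Consider finitely many distinct points $x_i\in U(\mf o)$. For a set $T$ of indices, put
$$
\Lambda_T:=\operatorname{im}\big(\sO(U)\otimes\mf o\longrightarrow\mf o^T,\ g\mapsto(g(x_i))_{i\in T}\big)\quad\text{and}\quad\delta(T):=\length(\mf o^T/\Lambda_T).
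$$
Thus $\Lambda_T$ is the coordinate ring of the union of the sections $x_i$, and $\delta(T)$ is the $\delta$-invariant of this curve. It is finite because the points are distinct.

Let $e_i$ be the standard basis of $\mf o^T$. For $i\in T$, the kernel of the surjection $\Lambda_T\to\Lambda_{T\setminus\{i\}}$ has the form $\varpi^{c_i(T)}\mf o\,e_i$. Comparing colengths, we find
\begin{equation}\label{eq:marginal}
c_i(T)=\delta(T)-\delta(T\setminus\{i\}).
\end{equation}
Set $c(T):=\sum_{i\in T}c_i(T)$ and $\epsilon:=2^{-n-1}$.

\begin{lemma}\label{lem:cond}
We have $c(T)\geq(1+\epsilon)\,\delta(T)$.
\end{lemma}

\begin{proof}
We first check that every ideal $I$ of finite colength in $S=\kappa[[z_0,\ldots,z_n]]$ satisfies
\begin{equation}\label{eq:square}
\length(S/I^2)\leq2^{n+1}\length(S/I).
\end{equation}
View $I$ as an ideal of the polynomial ring, and let $I_0$ be its initial ideal for a monomial order. The initial ideal of $I^2$ contains the squares of all monomials of $I_0$. These squares generate the extension of $I_0$ under the substitution $z_i\mapsto z_i^2$, which is free of rank $2^{n+1}$. This proves \eqref{eq:square}.

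Now write $c=c(T)$ and $\delta=\delta(T)$, and consider the conductor $\mf c:=\bigoplus_i\varpi^{c_i(T)}\mf o\,e_i$. It is an ideal of both $\Lambda_T$ and $\mf o^T$, and $\mf c^2=\bigoplus_i\varpi^{2c_i(T)}\mf o\,e_i$. Hence
$$
\length(\Lambda_T/\mf c)=c-\delta\quad\text{and}\quad\length(\Lambda_T/\mf c^2)=2c-\delta.
$$
In particular, $c\geq\delta$. The inverse image of $\mf c$ in $\sO(U)\otimes\mf o$ defines a subscheme supported at the specializations of the $x_i$. At each of these points the completed local ring is isomorphic to $S$. Summing \eqref{eq:square} over them gives $2^{n+1}(c-\delta)\geq2c-\delta\geq\delta$.
\end{proof}

\begin{proposition}\label{prop:split}
Every set $T$ of indices has a partition $T=T_1\sqcup\cdots\sqcup T_t$ into $t=t(n)$ possibly empty parts such that
$$
\delta(T_1)+\cdots+\delta(T_t)\leq\frac{\delta(T)}{2n}.
$$
\end{proposition}

\begin{proof}
For $0<\theta\leq1$, let $T_\theta\subseteq T$ be the random subset that contains each index independently with probability $\theta$. The expected value $F(\theta):=\mathbb E\,\delta(T_\theta)$ is a polynomial in $\theta$. Differentiating in the probability of each index separately (the Margulis--Russo formula), we get
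$$
F'(\theta)=\sum_{i\in T}\mathbb E\big[\delta(T_\theta\cup\{i\})-\delta(T_\theta\setminus\{i\})\big].
$$
The expression in brackets is independent of the event $i\in T_\theta$, which has probability $\theta$. So \eqref{eq:marginal} and Lemma \ref{lem:cond} give
$$
\theta F'(\theta)=\mathbb E\,c(T_\theta)\geq(1+\epsilon)F(\theta).
$$
Thus $\theta^{-1-\epsilon}F(\theta)$ is nondecreasing, and $F(\theta)\leq\theta^{1+\epsilon}\delta(T)$.

Now assign each index to one of $t$ parts, uniformly and independently. The expected value of $\sum_j\delta(T_j)$ is $tF(1/t)\leq t^{-\epsilon}\delta(T)=\delta(T)/2n$. Some partition does at least as well as this average.
\end{proof}

\subsection{Case of Higher Order Embeddings}
Here we prove Theorem \ref{thm:kva}. The line bundle $G$ is very ample, so $L$ is globally generated and has no higher cohomology. The case $N=0$ is Kodaira vanishing. Let $1\leq N\leq k$, write $[N]:=\{1,\ldots,N\}$, and take $Y=X\times X^N$ and $\sI$ as in Lemma \ref{lem:diag}.

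For a nonempty subset $T\subseteq\{0,1,\ldots,N\}$, let $\mf b_T\subseteq\sO_Y$ be the ideal generated by the determinants $\det\big(g_l(x_i)\big)_{l,i\in T}$ with $g_l\in H^0(X,G)$. It is nonzero, as $G$ is $k$-very ample. Define
$$
\mf a:=\sum_{[N]=T_1\sqcup\cdots\sqcup T_t}\ \prod_{j=1}^t\mf b_{T_j\cup\{0\}}\quad\text{and}\quad\sJ:=\sJ(\mf a^n).
$$
Both ideals are $\mf S_N$-invariant, and $\mf a\otimes(G^t\boxtimes G^{\boxtimes N})$ is globally generated. By (M3) and the hypotheses on $L$ and $B$,
\begin{equation}\label{eq:nadel}
H^i\big(Y,\sJ\otimes(B\boxtimes L^{\boxtimes N})\big)=0\quad\text{for $i>0$.}
\end{equation}
Note that $\mf a\subseteq\sI_i$ for each $i$, and that the blow-up of $\{x_0=x_i\}$ gives a divisor of log discrepancy $n$. So (M1) shows that $\sJ\subseteq\sI$.

\begin{lemma}\label{lem:alt}
Let $U\subseteq X$ be an affine open set on which $G$ is trivial. If $f\in H^0(U^{N+1},\sI)$ is alternating in $x_1,\ldots,x_N$, then $f\in H^0(U^{N+1},\sJ)$.
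\end{lemma}

\begin{proof}
Let $E$ be a prime divisor over $Y$ whose center meets $U^{N+1}$. Let $\mf o$ be its valuation ring, and put $v:=\ord_E$. The projections define distinct points $x_0,\ldots,x_N\in U(\mf o)$, so the notation of the previous subsection applies. Set $\rho_i:=v(\sI_i)$ for $i\in[N]$, and $\rho:=\sum_i\rho_i$. We estimate the three terms in (M1).

\smallskip
\emph{The function.} Since $f$ is alternating, it is a sum of terms $g_0(x_0)\det\big(g_l(x_i)\big)_{l,i\in[N]}$ with $g_l\in\sO(U)$. The rows of each of these matrices lie in the lattice $\Lambda_{[N]}\subseteq\mf o^N$. Therefore
\begin{equation}\label{eq:f}
v(f)\geq\delta([N]).
\end{equation}

\emph{The log discrepancy.} Take a closed point of the center of $E$, and local coordinates $y_1,\ldots,y_n$ on $X$ at its image under $x_0$. This point lies on $\{x_0=x_i\}$ for every $i$ with $\rho_i>0$. For these $i$, the functions $y_l(x_i)-y_l(x_0)$ lie in $\sI_i$, and together they form part of a coordinate system on $Y$. By (M2),
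\begin{equation}\label{eq:disc}
\alpha(E)\geq n\rho.
\end{equation}

\emph{The ideal.} For nonempty $T\subseteq\{0,\ldots,N\}$, the closed subscheme $\operatorname{Spec}\Lambda_T$ of $X\times\operatorname{Spec}\mf o$ is finite and flat over $\mf o$, of degree $|T|\leq k+1$. The condition of $k$-very ampleness persists under field extension, because it says that a map of vector bundles on the Hilbert scheme of points is surjective. We apply it to the special fiber. By Nakayama's lemma, $H^0(X,G)\otimes\mf o\to\Lambda_T$ is then surjective. Taking maximal minors gives $v(\mf b_T)=\delta(T)$.

For each $i\in[N]$, choose $g_i\in\sO(U)$ with $v(g_i(x_0)-g_i(x_i))=\rho_i$. If $T\subseteq[N]$, then $\prod_{i\in T}(g_i-g_i(x_i))\in\sO(U)\otimes\mf o$ vanishes at every $x_i$ with $i\in T$, and its value at $x_0$ has valuation $\sum_{i\in T}\rho_i$. Thus $c_0(T\cup\{0\})\leq\sum_{i\in T}\rho_i$, and \eqref{eq:marginal} gives
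$$
v(\mf b_{T\cup\{0\}})=\delta(T\cup\{0\})\leq\delta(T)+\sum_{i\in T}\rho_i.
$$
Using the partition of $[N]$ provided by Proposition \ref{prop:split}, we obtain
\begin{equation}\label{eq:a}
n\,v(\mf a)\leq\tfrac12\delta([N])+n\rho.
\end{equation}

It follows from \eqref{eq:f} and \eqref{eq:a} that
$$
v(f)+\alpha(E)-n\,v(\mf a)\geq\tfrac12v(f)+\big(\alpha(E)-n\rho\big).
$$
Both terms on the right are nonnegative by \eqref{eq:disc}. If $\rho=0$, the second is positive. If $\rho>0$, the first is positive, since $f\in\sI$. Hence $f$ lies in $\sJ$ by (M1).
\end{proof}

Let $\pi\colon Y\to Y/\mf S_N$ be the quotient map. Every finite subset of $X$ lies in an affine open set $U$ on which $G$, $L$ and $B$ are trivial. So the affine sets $U^{N+1}/\mf S_N$, for such $U$, cover the quotient. Lemma \ref{lem:alt} now shows that
$$
\pi_*\big(\sJ\otimes(B\boxtimes L^{\boxtimes N})\big)^{\sgn}=\pi_*\big(\sI\otimes(B\boxtimes L^{\boxtimes N})\big)^{\sgn}.
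$$
As $\pi$ is finite and the sign part is a direct summand, the left side has no higher cohomology by \eqref{eq:nadel}. By Lemma \ref{lem:diag}, the cohomology of the right side is that of $\wedge^NM_L\otimes B$. This proves the vanishing in Theorem \ref{thm:kva}. For the last assertion, take $L=K_X+dG+Q$ and $B=L^{q-1}$ with $q\geq 2$, and use the first formula of Proposition \ref{prop:koszul}. \qed

\subsection{General Case}
We next prove Theorems \ref{thm:eff} and \ref{thm:main}. Both follow from the proposition below.

\begin{proposition}\label{prop:higher}
Let $H\succeq K_X$ be very ample, let $L$ and $F$ be line bundles with $L\succeq mH$ and $F\succeq mH$, and let $1\leq s\leq n$. Then
$$
H^i(X,\wedge^NM_L\otimes F)=0\quad\text{for $i\geq s$ and $0\leq N\leq\Delta_s(H)-2$.}
$$
\end{proposition}

\begin{proof}
Put $\Delta:=\Delta_s(H)$. The case $N=0$ is Kodaira vanishing, so we may assume that $\Delta\geq3$. Set $H':=(n+2)^nH$ and $G:=3n^2H'$, so that $mH=(nt+1)G$. Embed $X$ by $|H'|$. By Lemma \ref{lem:span}, every $s$-dimensional subvariety $V$ satisfies $\dim\langle V\rangle+1\geq\Delta$. Applying Lemma \ref{lem:cut} and Bertini's theorem $s-1$ times, we obtain smooth varieties
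$$
X=X_0\supseteq X_1\supseteq\cdots\supseteq X_{s-1}=:X'
$$
such that $X_j$ is a divisor of class $2nH'$ on $X_{j-1}$, and every curve in $X'$ spans a linear space of dimension at least $\Delta-1$. By adjunction, we have on each $X_j$
\begin{equation}\label{eq:adj}
K_{X_j}+nH'\preceq\big(1+2n(n-1)+n\big)H'\prec G.
\end{equation}

Let $\xi\subseteq X'$ be a finite subscheme of length at most $\Delta-1$. Then $\dim\langle\xi\rangle\leq\Delta-2$, so $X'\cap\langle\xi\rangle$ is finite. Lemma \ref{lem:interp} on $X'$ and \eqref{eq:adj} show that $\xi$ imposes independent conditions on $G|_{X'}$. In other words, $G|_{X'}$ is $(\Delta-2)$-very ample.

By \eqref{eq:adj} and Kodaira vanishing, each restriction map $H^0(X_{j-1},L)\to H^0(X_j,L)$ is surjective. Hence $M_L|_{X'}$ is the direct sum of $M_{L|_{X'}}$ and a trivial bundle. It follows that $\wedge^NM_L|_{X'}$ is a direct sum of bundles $\wedge^{N'}M_{L|_{X'}}$ with $N'\leq N$. Moreover, both $L$ and $F$ are $\succ K_{X'}+ntG$ on $X'$, and $t(\dim X')\leq t$. Put $\sE:=\wedge^NM_L\otimes F$. Theorem \ref{thm:kva} on $X'$ gives the case $j=s-1$ of the statement
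\begin{equation}\label{eq:ind}
H^i\big(X_j,\sE(lH')|_{X_j}\big)=0\quad\text{for all $i\geq s-j$ and $l\geq0$.}
\end{equation}
Assume \eqref{eq:ind} for some $j\geq1$. For $i\geq s-j+1$ and $l\geq0$, the restriction sequence shows that
$$
H^i\big(X_{j-1},\sE(lH')|_{X_{j-1}}\big)\longrightarrow H^i\big(X_{j-1},\sE((l+2n)H')|_{X_{j-1}}\big)
$$
is injective. These groups vanish for $l\gg0$ by Serre's theorem, and hence for all $l\geq0$. So \eqref{eq:ind} holds for $j-1$. The case $j=l=0$ is the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
The line bundle $L$ is very ample, and Proposition \ref{prop:koszul} applies by Kodaira vanishing. Use Proposition \ref{prop:higher} with $s=q-1$, $N=p+q-1$ and $F=B\otimes L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a very ample $A'$, and put $A:=K_X+(n+2)A'$. Every line bundle $H\succeq A$ is very ample and satisfies $H\succeq K_X$. Choose an exact sequence
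\begin{equation}\label{eq:res}
\textstyle\bigoplus A^{-a_n}\longrightarrow\cdots\longrightarrow\bigoplus A^{-a_1}\longrightarrow\bigoplus A^{-a_0}\longrightarrow B\longrightarrow0
\end{equation}
with all $a_i\geq0$, and let $a:=\max_ia_i$.

The set of classes $\gamma\in N^1(X)_{\mathbb R}$ with $0\preceq\gamma\preceq A$ has nonempty interior. So a sufficiently large dilate of it meets every translate of the lattice of integral classes. Thus there is an integer $e\geq1$ such that every real class $\gamma$ admits a line bundle $H$ with $\gamma\preceq H\preceq\gamma+eA$. Define
$$
C:=\tfrac12(2m)^{-n}\quad\text{and}\quad A_0:=\lambda A,
$$
where $\lambda$ is an integer with $\lambda\geq2(a+me)$ and $C\lambda>n+1$.

Let $L\succeq A_0$, and choose a line bundle $H$ with
$$
\tfrac1{2m}L\preceq H\preceq\tfrac1{2m}L+eA.
$$
Then $H\succeq A$ and $L-aA\succeq mH$. For $1\leq s\leq n$, we also have
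\begin{equation}\label{eq:compare}
\Delta_s(H)\geq2C\Delta_s(L)\quad\text{and}\quad C\Delta_s(L)\geq C\lambda>n+1.
\end{equation}
Kodaira vanishing and \eqref{eq:res} give $H^i(X,B\otimes L^j)=0$ for $i,j>0$, so Proposition \ref{prop:koszul} applies.

Let $s:=q-1$ and $0\leq p\leq C\Delta_s(L)$. By \eqref{eq:compare}, we have $p+q<\Delta_s(H)$, that is, $p+s\leq\Delta_s(H)-2$. Proposition \ref{prop:higher} gives
$$
H^{s+i}(X,\wedge^{p+s}M_L\otimes L\otimes A^{-a_i})=0\quad\text{for $0\leq i\leq n$.}
$$
Tensor \eqref{eq:res} with $\wedge^{p+s}M_L\otimes L$ and break it into short exact sequences. We conclude that $K_{p,q}(X,B;L)=H^s(X,\wedge^{p+s}M_L\otimes B\otimes L)=0$.
\end{proof}

\subsection{Sharpness}
It remains to prove Proposition \ref{prop:sharp}. We restrict the resolution to a linear space, following the method of Eisenbud--Green--Hulek--Popescu \cite{EGHP}. Keep the notation of the preceding proof, with $s=q-1$. Since $L\succeq\lambda A$ and $A$ is very ample,
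\begin{equation}\label{eq:gap}
\Delta_l(L)\geq\lambda\Delta_s(L)\quad\text{for $s<l\leq n$.}
\end{equation}

Embed $X$ by $|L|$, and choose an $s$-dimensional subvariety $V$ of degree $\Delta_s(L)$. Write $\Pi:=\langle V\rangle=\nP^{h-1}$. The degree of $V$ exceeds its codimension in $\Pi$, so $h\leq\Delta_s(L)+s$. We claim that $Z:=X\cap\Pi$ has dimension $s$. Indeed, $L-(n+2)^nH$ is globally generated. So Lemma \ref{lem:span}, \eqref{eq:compare} and \eqref{eq:gap} show that any subvariety $V'\subseteq X$ of dimension $s+1$ satisfies
$$
h_{V'}(L)\geq\Delta_{s+1}(H)\geq2C\lambda\Delta_s(L)>h,
$$
and therefore does not lie in $\Pi$.

Sheafify the minimal free resolution of the section module of $B$, and restrict it to $\Pi$. This gives a complex $\sE_\bullet$ with
$$
\sE_p=\bigoplus_{q'}K_{p,q'}(X,B;L)\otimes\sO_\Pi(-p-q').
$$
Its homology sheaves are supported on $Z$, and its zeroth homology is $B|_Z$. As $\dim Z=s$, we get $\mathbb H^s(\Pi,\sE_\bullet)=H^s(Z,B|_Z)$. This group surjects onto $H^s(V,B|_V)\neq0$. Hence $H^{s+p}(\Pi,\sE_p)\neq0$ for some $p\geq0$. This forces $s+p=h-1$, and $K_{p,q'}(X,B;L)\neq0$ for some $q'$ with $p+q'\geq h$. Thus $p<\Delta_s(L)$ and $q'\geq q$. By \eqref{eq:gap}, we have $p\leq C\Delta_l(L)$ for $s<l\leq n$. So Theorem \ref{thm:main} and Proposition \ref{prop:koszul} exclude $q'>q$, and $K_{p,q}(X,B;L)\neq0$.

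Finally, we check the two examples. If $A$ is very ample, a general projection gives a finite map $\varphi\colon V\to\nP^s$ with $\varphi^*\sO_{\nP^s}(1)=A|_V$. The trace splits $\sO_{\nP^s}\to\varphi_*\sO_V$, so $H^s(V,A^{-s-1}|_V)$ contains $H^s(\nP^s,\sO_{\nP^s}(-s-1))\neq0$. If $X$ is finite over its image in an abelian variety, then some holomorphic $s$-form on the abelian variety has nonzero pullback to a resolution $\widetilde V$ of $V$. The conjugate form gives a class in $H^s(V,\sO_V)$ whose image in $H^s(\widetilde V,\sO_{\widetilde V})$ is nonzero. \qed

\section{Open Problems}\label{sec:open}

Theorem \ref{thm:main} and Proposition \ref{prop:sharp} determine, up to a constant, where the $q$-th row begins for many $B$, but not for all. For example, $\sO(a,d)$ on $\nP^1\times\nP^1$ has the property $N_{2a+2d-3}$ by \cite{GP}, whereas $\Delta_1=\min\{a,d\}$. In this example the curves of least degree have $H^1(\sO)=0$.

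\begin{problem}
Fix a line bundle $B$ and $2\leq q\leq n$. Is the least $p$ with $K_{p,q}(X,B;L)\neq0$ comparable, uniformly for $L\succeq A_0$, to the least $L$-degree of a $(q-1)$-dimensional subscheme $Z$ with $H^{q-1}(Z,B|_Z)\neq0$?
\end{problem}

Our proof needs smoothness and characteristic zero, chiefly for Nadel vanishing. The argument of \cite{Park1} needs neither.

\begin{problem}
Does Theorem \ref{thm:main} hold for arbitrary projective varieties over an algebraically closed field?
\end{problem}

We have not tried to optimize $t(n)$ and $m(n)$. They are far too large to say anything about the exact range for Veronese embeddings predicted in \cite{EL2}. Most of the loss occurs in Lemma \ref{lem:cond}, where $n+1$ sections through one point with independent tangent directions show that $\epsilon$ cannot exceed $1/n$.

\begin{problem}
Find the least $d=d(n)$ such that $K_X+dG$ has the property $N_{k-1}$ for every smooth $n$-fold $X$, every $k\geq1$, and every $k$-very ample line bundle $G$ on $X$. Is $d(n)$ bounded by a linear function of $n$?
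\end{problem}

\end{document}
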